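\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Kthree}{\mathrm{K3}}
\newcommand{\latt}[1]{\langle #1\rangle}
\newcommand{\Msp}[1]{\cM^{[2],\mathrm{split}}_{#1}}

\begin{document}

\title{A moduli space of irreducible symplectic manifolds\\ of Kodaira dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the moduli space of deformation $\Kthree^{[2]}$ manifolds with a split polarisation of degree~$18$ has Kodaira dimension zero, and that it has a minimal model with trivial canonical class. This settles one of the two cases in which Gritsenko, Hulek and Sankaran showed only that the Kodaira dimension is non-negative.
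\end{abstract}

\section{Introduction}

A deformation $\Kthree^{[2]}$ manifold is an irreducible symplectic fourfold $X$ obtained by deforming the Hilbert square of a $\Kthree$ surface. A primitive polarisation $h$ on $X$ has an even Beauville degree $2d$, and is called split if $(h,H^2(X,\ZZ))=\ZZ$. For each $d$ such pairs $(X,h)$ have an irreducible moduli space $\Msp{2d}$ of dimension~$20$, which is birational to a modular variety of orthogonal type.

O'Grady~\cite{OG} showed that this space is unirational for $d=1$. Gritsenko, Hulek and Sankaran~\cite{GHS2} proved that it is of general type for $d\ge12$, and that it carries a canonical form if $d=9$ or $d=11$. Their method has been extended to other polarisations and to higher dimensions by Barros, Beri, Brakkee and Flapan~\cite{BBBF}. It gives only lower bounds for the Kodaira dimension, and we know of no upper bound in the literature for $d=9$ or $d=11$.

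Here we settle the case $d=9$. Our main result, Theorem~\ref{main}, says that every plurigenus of $\Msp{18}$ is equal to~$1$. Thus the Kodaira dimension is zero, and the bound of~\cite{GHS2} is sharp in this degree. We also show that $\Msp{18}$ is birational to a projective variety with terminal singularities and trivial canonical class. We have not been able to decide the case $d=11$: the difficulty is explained in Remark~\ref{eleven}.

Orthogonal modular varieties of Kodaira dimension zero were found by Gritsenko~\cite{Gr} and Wang~\cite{Wa} in smaller dimensions. There the canonical form comes from a strongly reflective cusp form, and uniqueness follows from the Koecher principle. Our canonical form is the quasi pull-back of the Borcherds form used in~\cite{GHS2}, and it has further zeros along an arrangement of hyperplanes. In Section~\ref{sec:modular} we reduce the main theorem to a Koecher principle for modular forms with poles on that arrangement.

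Such a principle was proved by Looijenga~\cite[Corollary~7.5]{Lo} for arrangements with no intersections of very small dimension, and Wang and Williams~\cite[\S2]{WW} reproved it by repeated quasi pull-back. Our arrangement does have such intersections. In Section~\ref{sec:koecher} we follow the poles down to codimension~$18$, as Wang and Williams do, and then use a new argument. A function that vanishes on many reflection hyperplanes through an intersection cannot have its worst pole there unless that pole has high order. The least possible order is measured by a local invariant, which we call the index, and we need the index to exceed the weight~$20$.

This inequality is the main technical point. In Section~\ref{sec:index} we estimate the index of some basic arrangements, using pencils of polynomials and a degree formula of Proudfoot and Speyer~\cite{PS}. In Section~\ref{sec:roots} we apply the estimates to the root systems of rank $23$ and $24$ that can occur. No computer calculation is needed.

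\section{Modular forms and plurigenera}\label{sec:modular}

We put
\[
L=2U\oplus2E_8(-1)\oplus\latt{-2}\oplus\latt{-18},\qquad \Gamma=\widetilde{\mathrm O}^+(L),
\]
and write $\cD$ for the symmetric domain of $L$ and $\cD^\bullet$ for its affine cone. A modular form of weight $k$ is homogeneous of degree $-k$ on $\cD^\bullet$. The space $\Msp{18}$ is irreducible~\cite{Ap}, and by the Torelli theorem of Verbitsky and Markman's description of the monodromy it is birational to $\Gamma\backslash\cD$ (see~\cite{Mar}, \cite{GHS3}).

\begin{theorem}\label{main}
Let $Y$ be a smooth projective model of $\Msp{18}$.
\begin{itemize}
\item[(i)] $h^0(Y,mK_Y)=1$ for every $m\ge1$. In particular $Y$ has Kodaira dimension zero.
\item[(ii)] $Y$ is birational to a projective variety with terminal singularities whose canonical divisor is linearly trivial.
\end{itemize}
\end{theorem}

Let $\alpha_i$ and $\varpi_i$ be the simple roots and fundamental weights of $E_7$, numbered as in Bourbaki. The vector $l=\varpi_3+\varpi_6\in E_7$ has norm $18$ and is primitive in $E_7^\vee$. So $A_1\oplus\ZZ l$ is primitive in $E_8$, and we get a primitive embedding of $L$ in $II_{2,26}=2U\oplus3E_8(-1)$. The orthogonal complement is $K(-1)$, where $K=l^\perp_{E_7}$ has the basis
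\[
\alpha_1;\qquad \alpha_7;\qquad \alpha_2,\ \alpha_4,\ \alpha_5;\qquad v=\alpha_3-\alpha_6 .
\]
The first five vectors generate mutually orthogonal root systems $A_1$, $A_1$ and $A_3$, which we call the \emph{clusters}. They contain all $16$ roots of $K$. The vector $v$ has norm $4$, and its projections to the clusters have norms $\frac12$, $\frac12$ and $\frac34$.

\begin{definition}
Let $r$ be a root of $II_{2,26}$ such that $r^\perp\cap\cD$ is a non-empty hypersurface. This hypersurface is a \emph{wall} if $r\notin L$. It is a \emph{mirror} if $r\in L$ and it is not a wall. A \emph{flat} is a non-empty intersection of walls.
\end{definition}

Let $\Phi$ be the quasi pull-back to $\cD^\bullet$ of the Borcherds form $\Phi_{12}$ (see \cite{Bo}, \cite{BKPS}). It is a cusp form for $\Gamma$ of weight $12+8=20$ and character $\det$, and so defines a non-zero section of $K_Y$ (see \cite{GHS2} and \cite[\S8]{GHS3}). The form $\Phi_{12}$ has simple zeros on the root hyperplanes and no others. Hence $\Phi$ has a simple zero along each mirror, and the remaining components of its divisor are walls.

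We denote by $M^!_k$ the space of meromorphic modular forms for $\Gamma$ of weight $k$ and trivial character that are holomorphic away from the walls.

\begin{theorem}\label{koecher}
We have $M^!_0=\CC$, and $M^!_k$ is finite-dimensional for all $k>0$.
\end{theorem}

The proof occupies the remaining sections. We first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
A section of $mK_Y$ pulls back to a holomorphic modular form $F$ of weight $20m$ and character $\det^m$ (see \cite[\S1]{GHS1}). The reflection in a mirror belongs to $\Gamma$, so $F$ vanishes to order at least $m$ along it. Therefore $F/\Phi^m\in M^!_0=\CC$, which proves~(i).

For~(ii) we may assume that $Y$ has a morphism to the Baily--Borel compactification. Let $A$ be the pull-back of the line bundle of modular forms of some sufficiently divisible weight $k>0$. The same argument gives $h^0(mK_Y+aA)\le\dim M^!_{ak}$ for all $m,a\ge1$. As $A$ is big, $h^0(mK_Y+B)$ is bounded in $m$ for every divisor $B$: that is, $K_Y$ has numerical dimension zero. A smooth projective variety with this property has a minimal model with numerically trivial canonical class (\cite{Dr}, \cite{Go}). By~(i) that class contains an effective Weil divisor, which must be zero.
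\end{proof}

\section{A Koecher principle}\label{sec:koecher}

Let $G=h/\prod x_i^{a}$, where $h$ is holomorphic and the $x_i$ are affine linear functions. If $F$ is an affine subspace, the \emph{leading term} $G_F$ is obtained by replacing $h$ and each $x_i$ by its part of lowest degree in the coordinates normal to $F$. Its degree in those coordinates is $\ord_FG$. If one of $F$, $F'$ contains the other, then in coordinates adapted to both we have
\begin{equation}\label{nested}
\ord_{F'}G_F\ge\ord_{F'}G,
\end{equation}
because this holds for $h$, and holds with equality for each $x_i$.

\begin{definition}
A \emph{wall system} is a complex affine space $W$ with two disjoint finite sets of hyperplanes, called walls and mirrors, such that some intersection of walls is a point. Non-empty intersections of walls (including $W$) are flats, and flats of dimension~$0$ are \emph{vertices}. The system is \emph{linear} if all its hyperplanes pass through an origin.

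Let $\rho$ be the maximum of $1$ and the functions $|x|^{-1}$, where $x$ runs over equations of the walls. A non-zero rational function $G$ is \emph{moderate} if $|G|\le C\rho^M$ for some $C$ and $M$. We then put $\delta(G)=\max_F(-\ord_FG)\ge0$, the maximum being over all flats. The \emph{index} $\iota(W)$ is the infimum of $\delta(G)/m$ over all $m\ge1$ and all moderate $G$ that vanish to order at least $m$ on every mirror.
\end{definition}

\begin{lemma}\label{growth}
\begin{itemize}
\item[(i)] Let $W$ be linear and let $G$ be a homogeneous rational function of degree $-M\le0$, regular off the walls. If $\ord_FG\ge-M$ for all flats $F$, then $|G|\le C\max|x|^{-M}$. In particular $G$ is moderate.
\item[(ii)] A moderate function $G$ on any wall system satisfies $|G|\le C\rho^M$ for some $C$ if and only if $M\ge\delta(G)$.
\item[(iii)] If $G$ is moderate then $\ord_PG=-\delta(G)$ for some vertex $P$.
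\end{itemize}
\end{lemma}

\begin{proof}
(i) Blow up the flats in order of increasing dimension. Near any point, the preimage of the walls has an equation $u_1\cdots u_s=0$, where the $u_i$ are local coordinates corresponding to a chain of flats $F_1\subset\dots\subset F_s$. The function $G\cdot(u_1\cdots u_s)^M$ is holomorphic, and the equation of a wall containing $F_s$ is divisible by $u_1\cdots u_s$. By compactness the estimate holds on the unit sphere, and by homogeneity everywhere.

(ii) Necessity is seen by approaching a general point of a flat. For sufficiency, consider the cone over $W$, with homogenising coordinate $y$ and the extra wall $y=0$, and put
\begin{equation}\label{cone}
\widetilde G(z,y)=y^{-\delta(G)}G(z/y).
\end{equation}
If $F$ is a flat contained in $y=0$, then $\rho(z/y)$ is bounded near a general point of the exceptional divisor over $F$. So is $G(z/y)$, and hence $\ord_F\widetilde G\ge-\delta(G)$. For the other flats this inequality holds by definition. Now apply~(i) and put $y=1$.

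(iii) Let $\delta=\delta(G)$. If $\delta=0$ then $G$ is constant by~(ii). Otherwise choose $F$ with $\ord_FG=-\delta$, and write points of $W$ as $(f,n)$ with $f\in F$ and $n$ normal to $F$. By~(ii), the function $G_F(f,n)=\lim_{t\to0}t^\delta G(f,tn)$ is bounded by $C\max|x(n)|^{-\delta}$, where $x$ runs over the walls containing $F$. It is therefore independent of $f$. Every flat contains a vertex $P$, and \eqref{nested} gives $\ord_PG\le\ord_PG_F=-\delta$.
\end{proof}

A flat $Z\subset\cD$ is the orthogonal complement of a negative definite subspace of $L\otimes\QQ$. We write $V_Z$ for the complexification of this subspace. The walls and mirrors containing $Z$ make $V_Z$ a linear wall system.

\begin{theorem}\label{local}
If $Z\subset\cD$ is a flat of codimension $18$, then $\iota(V_Z)>20$.
\end{theorem}

We prove this in Section~\ref{sec:roots}, and assume it for the moment.

\begin{proof}[Proof of Theorem~\ref{koecher}]
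A flat is cut out by independent vectors of $L^\vee$ with norms between $-2$ and $0$, spanning a negative definite space. Only finitely many Gram matrices occur, so there are finitely many $\Gamma$-orbits of flats. In particular there is $\varepsilon>0$ such that $\iota(V_Z)\ge20+2\varepsilon$ for all $Z$ of codimension~$18$.

For a non-zero form $G$ of weight $\kappa\ge0$ with poles on the walls, put
\[
w_Z(G)=\kappa+\ord_ZG,\qquad w(G)=\min\{w_Z(G)\mid \operatorname{codim}Z\le18\}.
\]
Suppose that $G\in M^!_\kappa$ vanishes to order at least $m$ on the mirrors. We claim that
\begin{equation}\label{gap}
w(G)<0\quad\Longrightarrow\quad \kappa-w(G)\ge(20+2\varepsilon)m .
\end{equation}

Choose $Z$ attaining the minimum, and take the orthogonal projection to $V_Z$ as normal coordinates along the cone $Z^\bullet$. For general $z\in V_Z$ the leading term $G_Z(\,\cdot\,,z)$ is a non-zero meromorphic modular form of weight $w_Z(G)<0$ on $Z^\bullet$, for the subgroup of $\Gamma$ acting trivially on $V_Z$. Its poles lie on flats $Z'$ of codimension one in $Z$. If $\operatorname{codim}Z\le17$, then by~\eqref{nested} its order along $Z'$ is at least $w_{Z'}(G)-w_Z(G)\ge0$. It is then a holomorphic form of negative weight on a domain of dimension at least~$3$, contrary to the usual Koecher principle.

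So $Z$ has codimension $18$. At a general point of $Z^\bullet$ the leading term is a homogeneous function on $V_Z$ of degree $-M$, where $M=\kappa-w(G)$. By~\eqref{nested} and the choice of $Z$, it has order at least $-M$ along every flat and at least $m$ along every mirror. It is moderate by Lemma~\ref{growth}(i), so $M\ge m\,\iota(V_Z)$. This proves~\eqref{gap}.

Now let $0\ne f\in M^!_k$ with $k\ge0$, and consider the continuous function
\[
\psi(t)=\min\{w_Z(\Phi)+t\,w_Z(f)\mid\operatorname{codim}Z\le18\}
\]
on the interval $t\ge0$, $tk\le\varepsilon$. If $t=b/m$ with $m$ even, then \eqref{gap} applied to $\Phi^mf^b$ shows that $\psi(t)\notin(-\varepsilon,0)$. Since $\psi(0)>0$, it follows that $\psi\ge0$ on the whole interval.

If $k=0$ we let $t\to\infty$ and find that $f$ has no poles, so it is constant. If $k>0$ we take $t=\varepsilon/k$ and get a bound, independent of $f$, for the orders of its poles. Multiplication by a fixed power of $\Phi$ then embeds $M^!_k$ in a space of holomorphic modular forms.
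\end{proof}

\section{Estimates for the index}\label{sec:index}

Adding walls or removing mirrors cannot increase the index. An affine subspace that lies in no wall or mirror inherits a wall system (a mirror whose trace is a wall is discarded). If the general fibres of an affine map all have index at least $c$, then so has $W$. Restricting to a general line, we see that $\iota(W)>0$ as soon as there is a mirror.

If $V$ is linear and $y$ is a given non-zero linear form, we call $V^*=\{y=1\}$ the \emph{slice}. Then $\iota(V)\ge\iota(V^*)$. For a vertex $P$ of $W$ we write $W_P$ for the linear wall system formed by the hyperplanes through $P$.

\begin{lemma}\label{formal}
\begin{itemize}
\item[(i)] $\iota(W)\ge\min_P\iota(W_P)$.
\item[(ii)] $\iota(W_1\times W_2)\ge\iota(W_1)+\iota(W_2)$.
\end{itemize}
\end{lemma}

\begin{proof}
For~(i), replace $G$ by $G_P$ with $P$ as in Lemma~\ref{growth}(iii), and use \eqref{nested} and Lemma~\ref{growth}(i).

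For~(ii), write $G=\sum a_i\otimes b_i$, where the $a_i$ are a basis of the span of the functions $G(\,\cdot\,,z_2)$, adapted to the filtration by $\delta$. The $b_i$ are non-zero and lie in the span of the $G(z_1,\,\cdot\,)$. So all $a_i$ and $b_i$ are moderate and vanish to order at least $m$ on the mirrors.

Let $\bar a$ be the tuple of homogeneous parts of degree $-\delta(a)$ of $a$ at the vertices. By Lemma~\ref{growth}(iii) the $\bar a_i$ are linearly independent and the $\bar b_i$ are non-zero. Let $M$ be the maximum of $\delta(a_i)+\delta(b_i)$. The parts of degree $-M$ of $G$ at the vertices form the tuple $\sum\bar a_i\otimes\bar b_i$, summed over the $i$ attaining $M$. This is non-zero, so $\delta(G)\ge M\ge m(\iota(W_1)+\iota(W_2))$.
\end{proof}

\begin{lemma}\label{pencil}
Let $b_1,\dots,b_j\in\CC$ be distinct. Give $\CC^k$ the walls $z_a=b_i$ and the mirrors $z_a=z_{a'}$. Let $c\ge1$ be an integer and put $B=c(k-1)-j\binom c2$.
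\begin{itemize}
\item[(i)] If $jc\le k$, the index is at least $B$. The same is true for the system with walls $z_a=\pm\sqrt{b_i}$ and mirrors $z_a=\pm z_{a'}$.
\item[(ii)] The hyperplane $\sum z_a=\sigma$ has index at least $B-c/2$, provided that $jc\le k-2$, or that $jc=k-1$ and $\sigma-c\sum b_i$ is none of the $b_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\eta=0$ in case~(i) and $\eta=1$ in case~(ii). Replacing $G$ by the product of its transforms under $S_k$, we may assume that it is symmetric. Choose a monic polynomial $Q_1$ of degree $k$ with a root of multiplicity $c$ at each $b_i$ and all other roots simple. In case~(ii) we can arrange that the roots have sum $\sigma$. Let $Q_0$ be the monic polynomial whose roots form a general point of our space, and let $H(t)$ be the value of $G$ at the roots of $Q_0+tQ_1$.

For bounded $t$ these roots stay away from the $b_i$, so $H$ is a non-zero polynomial. As $t\to\infty$ we have $\rho=O(|t|^{1/c})$, so $\deg H\le\delta(G)/c$.

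The map $t=-Q_0/Q_1$ of $\PP^1$ to itself has total ramification $2k-2$. Of this, $j(c-1)$ lies over $\infty$. The part over $-1$ is $\eta$, because $Q_0-Q_1$ is square-free of degree $k-1-\eta$. The rest gives zeros of the discriminant, whose $m$th power divides $G^2$. Hence $2\deg H\ge m(2k-2-j(c-1)-\eta)$, as required.

For the second system in~(i), we symmetrise over sign changes as well and regard $G$ as a function of the $u_a=z_a^2$. The distance from $z_a$ to $\pm\sqrt{b_i}$ is at least a constant times $\min(1,|u_a-b_i|)$, so the first case applies.
\end{proof}

For a central essential arrangement $\cA$ let $\mu(\cA)$ be the absolute value of its M\"obius number. We write $\cA^H$ for the restriction to a hyperplane $H$, and $\cA_\ell$ for the localisation at a one-dimensional flat $\ell$. Weisner's theorem and deletion--restriction (see~\cite{OT}) give
\begin{equation}\label{weisner}
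\sum_{\ell\not\subset H}\mu(\cA_\ell)=\mu(\cA\cup\{H\})=
\begin{cases}\mu(\cA)&\text{if }H\in\cA,\\ \mu(\cA)+\mu(\cA^H)&\text{if }H\notin\cA.\end{cases}
\end{equation}

\begin{lemma}\label{volume}
If $V$ is linear with set of walls $\cA$, then $\iota(V)\ge\sum_H\mu(\cA^H)/\mu(\cA)$, where $H$ runs over the mirrors. The same bound holds for the slice $V^*$ if the hyperplane $y=0$ is made into a wall.
\end{lemma}

\begin{proof}
By Lemma~\ref{growth}(iii), or by~\eqref{cone} for the slice, we may take $G$ homogeneous of degree $-M$ with $|G|\le C\max|x|^{-M}$. The functions $1/x$ embed the complement of the walls in $\PP(V)$ into a projective space. The closure of the image has degree $\mu(\cA)$ by \cite[Lemma~2]{PS}, and likewise the closure of the image of $H$ has degree $\mu(\cA^H)$. The estimate says that $G$ is a regular section of $\mathcal O(M)$ on the normalisation. Taking the degree of its divisor gives $M\mu(\cA)\ge m\sum_H\mu(\cA^H)$.
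\end{proof}

We need two special systems, both coming from $E_6$.

\begin{lemma}\label{fifteen}
Let $V=\{z\in\CC^6\mid\sum z_a=0\}$, with walls $z_a+z_b=0$ for $a<b\le6$ and mirrors $z_a=z_b$ for $a<b\le5$. Put $y=z_6$. Then $\iota(V)\ge\frac{220}{83}$ and $\iota(V^*)\ge\frac{65}{27}$.
\end{lemma}

\begin{proof}
The one-dimensional flats form three $S_6$-orbits. The last three columns of the table count those on which the given form is non-zero.
\[
\begin{array}{|c|c|c|c|c|c|}\hline
\ell&\text{number}&\mu(\cA_\ell)&z_1+z_2&z_1-z_2&z_6\\ \hline
(1,1,1,-1,-1,-1)&10&20&4&6&10\\
(1,-1,0,0,0,0)&15&8&8&9&5\\
(3,1,-1,-1,-1,-1)&30&1&22&18&30\\ \hline
\end{array}
\]
The first localisation is the restriction to $\sum z_a=0$ of the graphic arrangement of $K_{3,3}$. The latter has $\mu=31$, so \eqref{weisner} gives $6\cdot7+9-31=20$. The second consists of the six pairwise sums of four variables and their total. The third consists of four independent hyperplanes.

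By~\eqref{weisner} we find $\mu(\cA)=166$, and $\mu(\cA^H)=210-166=44$ for each of the ten mirrors. So $\iota(V)\ge440/166$.

Adding the wall $z_6=0$ changes $166$ to $270$. On the subspace $z_4=z_5$, $z_6=0$ the walls become $z_a$, $z_a+z_b$ ($a,b\le3$) and $z_1\pm z_2\pm z_3$. These ten lines in $\PP^2$ have nine double, six triple and three quadruple points, so $\mu=9+12+9-9=21$. Thus $44$ changes to $65$, and $\iota(V^*)\ge650/270$.
\end{proof}

\begin{lemma}\label{sixteen}
Let $V=\{(a,b)\in\CC^4\times\CC^4\mid\sum a_i=\sum b_i=0\}$, with the sixteen walls $a_i=b_j$ and with mirrors $a_i=a_j$ and $a_i+a_j=b_1+b_l$ for $i<j$ and $l=3,4$. Put $y=b_1+b_2$. Then $\iota(V^*)\ge\frac{31}6$.
\end{lemma}

\begin{proof}
We may take $G$ symmetric in the $a_i$, and homogeneous of degree $-M$ as in~\eqref{cone}. Choose general $\lambda_1,\dots,\lambda_4$ with sum zero, and put
\[
P(x)=\prod(x-b_i),\qquad Q(x)=P(x)\sum\frac{\lambda_i}{x-b_i}.
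\]
For given $b$ with distinct entries, $Q$ is a general quadratic. Let $H(b,\tau)$ be the value of $G$ when the $a_i$ are the roots of $P-Q/\tau$. It is not identically zero.

Let $\rho_0$ be the maximum of $|y|^{-1}$ and the $|b_i-b_j|^{-1}$. The equation $\sum_j\lambda_j/(a_i-b_j)=\tau$ shows that $|a_i-b_j|^{-1}\le C\max(|\tau|,\rho_0)$. Hence $H$ is a polynomial in $\tau$, of degree $n\le M$ say. By Cauchy's estimate its leading coefficient $h(b)$ satisfies $|h|\le C\rho_0^{M-n}$.

The map $\tau=Q/P$ has five ramification points over $\CC^*$. As in Lemma~\ref{pencil} they give at least $5m/2$ zeros of $H$. Next put $q_1=(x-b_1)(x-b_3)$ and $q_2=(x-b_2)(x-b_4)$, and write $Q=r_1q_2+r_2q_1+r_0$. At $\tau_3=-r_1r_2/r_0$ we have
\[
P-Q/\tau_3=(q_1-r_1/\tau_3)(q_2-r_2/\tau_3),
\]
so two of the $a_i$ have sum $b_1+b_3$. This gives $m$ more zeros of $H$, and exchanging $b_3$ and $b_4$ gives another $m$. Thus $n\ge9m/2$.

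The determinant of $q_1,q_2,1$ is a constant multiple of $b_1+b_3$. At a general point where it vanishes, $q_1-q_2$ is a non-zero constant. By Cramer's rule $r_0$, $r_1$, $r_2$, and hence $\tau_3$, have simple poles along $b_1+b_3=0$. Since $(\tau/\tau_3-1)^m$ divides $H$, Gauss's lemma shows that $h$ vanishes to order at least $m$ there. The same holds along $b_1+b_4=0$.

The seven walls $b_i=b_j$ and $y=0$ have $\mu=9$, and their restriction to either of these two hyperplanes has $\mu=3$. Lemma~\ref{volume} applied to $h$ gives $M-n\ge2m/3$. Hence $M\ge31m/6$.
\end{proof}

\section{Root systems of rank 23 and 24}\label{sec:roots}

In this section we prove Theorem~\ref{local}. We change the sign of the form on negative definite spaces, so that roots have norm~$2$.

Let $Z$ have codimension $18$ and let $R$ be the system of roots of $II_{2,26}$ lying in $(K\otimes\CC)\oplus V_Z$. That space has dimension $24$ and is spanned by $v$ and the roots of $R$ not orthogonal to $K$. So $R$ has rank $23$ or $24$, and no irreducible component of $R$ is orthogonal to $K$. As no cluster is orthogonal to $v$, \emph{no component of $R$ is orthogonal to $v$}. We use the standard coordinates for components of types $A$ and $D$.

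\begin{lemma}\label{nonmin}
If $|(r,v)|\ge2$ for some $r\in R$, then $\iota(V_Z)\ge25$.
\end{lemma}

\begin{proof}
In this case $v$ is a sum of two orthogonal roots, so $R$ has rank $24$ and at most two components. In each classical component, fix the coordinates involved in $v$ or in a cluster, and let the other $k$ vary. Every cluster involves a coordinate in the support of $v$, so Lemma~\ref{pencil}(i) applies with $j$ any bound for the size of that support.

If $R$ is irreducible then $k\ge24-4-5$, and $j=4$, $c=3$ gives at least~$30$. Otherwise $j=2$, and the lemma gives $\lfloor k^2/4\rfloor$. For two classical components $k_1+k_2\ge15$, and the total is at least~$28$. If one component is exceptional, the other is classical of rank at least~$16$. The clusters in it involve at most four coordinates outside the support of $v$, since two clusters can share a coordinate only if they involve the same pair of coordinates. So $k\ge10$, and we get~$25$.
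\end{proof}

From now on we assume that $v$ projects to a minuscule weight of each component.

\begin{definition}
A \emph{piece} is an irreducible root system of rank $n$ with a minuscule weight $\omega$ of norm $\nu$, containing some of the clusters, on which $\omega$ has the same projections as $v$. Its wall system $V$ is the orthogonal complement of its clusters. The walls come from the roots that fail to be orthogonal to $\omega$ or to a cluster, and the mirrors from the other roots. We put $e=\dim V$ and $y=(\omega,\,\cdot\,)$. The piece is \emph{active} if $y\ne0$ on $V$.
\end{definition}

The possibilities are as follows:
\begin{itemize}
\item $A^{(j)}_{N-1}$, with the $j$th fundamental weight, $j\le N/2$, and $\nu=j(N-j)/N$;
\item $D_n$ for $n\ge4$, with the vector weight and $\nu=1$, which we call \emph{type $D$};
\item $D^s_n$ for $n\ge5$, with a spinor weight and $\nu=n/4$;
\item $E_6$ with $\nu=4/3$, and $E_7$ with $\nu=3/2$.
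\end{itemize}
If $R$ has rank $23$ then $\sum\nu_i<4$, and orthogonal projection identifies $V_Z$ with $\prod V_i$. If $R$ has rank $24$ then $\sum\nu_i=4$, and $V_Z$ is the hyperplane $\sum y_i=0$ in $\prod V_i$.

\begin{lemma}\label{cut}
For any collection of pieces, let $P$ be a vertex of the slice $\sum y_i=1$ of $\prod V_i$. The wall system at $P$ is the product of the systems of another collection of pieces. These contain the same clusters, their total rank is one less, and their total norm is strictly smaller.
\end{lemma}

\begin{proof}
Take the components of the system of roots orthogonal to $P$. The clusters and the roots defining walls through $P$ span $P^\perp$, so as above no component is orthogonal to $\sum\omega_i$. The total norm drops by $1/(P,P)$.
\end{proof}

We next bound the index of a single piece. In $A^{(j)}_{N-1}$ the weight singles out $j$ of the $N$ coordinates, and each cluster involves one of these. The space $V$ has $e+1$ coordinates, taken modulo translation. We fix $j$ of them, including all those singled out, and apply Lemma~\ref{pencil} to the other $k=e+1-j$. On the slice, their sum is a linear function of the fixed ones plus a non-zero constant. We obtain
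\begin{align}
\iota(V)&\ge ce-j\tbinom{c+1}2&&\text{if }j(c+1)\le e+1,\label{Afree}\\
\iota(V^*)&\ge c(e-\tfrac12)-j\tbinom{c+1}2&&\text{if }j(c+1)\le e.\label{Aslice}
\end{align}
Put
\[
F(j,e)=\max_{c\ge0}\Bigl(ce-j\tbinom{c+1}2\Bigr)=\min_{e_1+\dots+e_j=e}\ \sum_i\tbinom{e_i}2 .
\]
Then \eqref{Afree} gives $\iota(V)\ge F(j,e)-\lambda$. Here the \emph{loss} $\lambda$ is the remainder of $e$ modulo $j$, except that $\lambda=0$ if this remainder is $j-1$. In particular there is no loss for $j\le2$.

In type $D$ every cluster involves the first coordinate. The number $k$ of other coordinates not involved in a cluster is $e-1$, unless the piece contains both clusters $A_1$, when $k=e$. Lemma~\ref{pencil}(i) with $j=1$ shows that $V$, and $V^*$ if the piece is active, have index at least $\binom k2=F(1,k)$. We put $j=1$ for pieces of type~$D$.

\begin{lemma}\label{small}
\begin{itemize}
\item[(i)] For $E_6$ or $E_7$ with no cluster, $\iota(V^*)\ge\frac{31}6$.
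\item[(ii)] For $E_6$ or $E_7$ with a single cluster $A_1$, $\iota(V)\ge\frac{220}{83}$ and $\iota(V^*)\ge\frac{65}{27}$.
\item[(iii)] For $D^s_5$, $D^s_6$, $A^{(2)}_5$ or $A^{(3)}_6$ with no cluster, $\iota(V^*)>2$.
\end{itemize}
\end{lemma}

\begin{proof}
After rescaling $y$, the roots of $E_6$ are, up to sign, the forms $z_a\pm z_b$ ($a<b\le5$) and $y+\frac12\sum\pm z_a$ with an even number of minus signs. Let the $a_i$ be the forms $\frac12(\pm z_1\pm z_2\pm z_3)$ with an even number of minus signs, and put
\[
b_1,b_2=-y\mp\tfrac12(z_4+z_5),\qquad b_3,b_4=y\pm\tfrac12(z_4-z_5).
\]
This gives the system of Lemma~\ref{sixteen}, with two more mirrors. If there is a cluster $A_1$ we may take it to be $y+\frac12\sum z_a$, and we get the system of Lemma~\ref{fifteen}. Removing the walls $z_a+z_6=0$ from the latter gives $D^s_5$.

For $E_7$ and $D^s_6$ we use Lemmas~\ref{formal}(i) and~\ref{cut}. They lead to collections of rank $6$ and $5$ respectively, and of norm less than $3/2$. Such a collection is $E_6$, or $D^s_5$, or one piece of type $D$, or it consists of pieces of type $A$ with $\sum j\le2$. In the last two cases the index is at least $6$ in dimension $6$, and at least $4$ in dimension~$5$.

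For $A^{(2)}_5$ and $A^{(3)}_6$ take $c=1$ in~\eqref{Aslice}.
\end{proof}

We call a piece \emph{long} if it is of type $D$, or of type $A$ with $N>3j$, and \emph{short} otherwise. Long pieces of type $A$ have $\nu>2j/3$. A collection of them with $\sum j=1,\dots,5$ has total norm at least
\begin{equation}\label{longnorm}
\tfrac34,\quad\tfrac{10}7,\quad\tfrac{21}{10},\quad\tfrac{36}{13},\quad\tfrac{55}{16}
\end{equation}
respectively. For $\sum j=4$ the norm exceeds $\frac{14}5$ except for $A^{(4)}_{12}$, and for $\sum j=5$ it exceeds $\frac72$ except for $A^{(5)}_{15}$.

The short pieces with $\nu<\frac74$ are
\begin{equation}\label{shortlist}
\begin{array}{c|cccccccc}
\nu&\frac12&\frac23&1&\frac65&\frac54&\frac43&\frac32&\frac{12}7\\[2pt] \hline
\rule{0pt}{14pt}&A_1&A_2&A^{(2)}_3&A^{(2)}_4&D^s_5&A^{(2)}_5,\,E_6&A^{(3)}_5,\,D^s_6,\,E_7&A^{(3)}_6
\end{array}
\end{equation}
Every short piece has $n\le14\nu/3$. The \emph{excess} $n-4\nu$ equals $\frac23$ for $E_6$, $1$ for $E_7$, $0$ for $D^s_n$ and $(N-2j)^2/N-1$ in type $A$. For a short piece of type $A$ it is at most $0$ if $\nu<\frac83$, and at most $\frac13$ if $\nu<\frac{13}4$.

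\begin{proposition}\label{rank23}
Suppose that a collection of pieces contains all three clusters, has total rank $23$, and has total norm less than $4$. Then $\sum\iota(V_i)>20$. This remains true if $V_i$ is replaced by $V_i^*$ for one active piece that is short or of type~$D$.
\end{proposition}

\begin{proof}
Let $J$ be the sum of the $j$ over the long pieces, and $w$ the number of pieces of type $D$. Let $s$ and $\sigma$ be the total rank and norm of the short pieces. Let $r$ be the total rank of the clusters in long pieces, where two clusters $A_1$ in the same piece of type $D$ count only once. Then $r\le\min(5,J+2)$. If $r\ge4$ the short pieces contain at most one cluster, of type $A_1$, and if $r=5$ they contain none.

The long pieces contribute at least $F(J,T)$ minus their losses, where
\[
T=23-s-w-r .
\]
We have $J\le5$ by the bound on the norm, and $J\ge1$ since $s\le14\sigma/3<23$. We consider the five cases in turn.

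\smallskip
1. Let $J=5$. If there were a short piece, the collection would be $A^{(5)}_{15}+A_1$, whose rank is too small. So $s=0$, and $w\le1$ by~\eqref{longnorm}. If $T\ge18$ we get at least $24-3$.

Otherwise $T=17$, $w=1$ and $r=5$. A piece with $j=3$ or $4$ then has $\nu<3j/4$, so $N<4j$. It contains at least $j-2$ clusters, so $e\le3j$. Now \eqref{Afree} with $c=0$, $1$ or $2$ gives $\iota(V)\ge3e-6j$. The pieces with $j\le2$ satisfy the same inequality, with $k$ in place of $e$ in type $D$. The total is at least $3\cdot17-30=21$.

\smallskip
2. Let $J=4$. For $w=3,2,1$ we have $\sigma<\frac14,\frac47,\frac9{10}$, so $s\le0,1,2$. For $w=0$ we have $\sigma<\frac{16}{13}$, and $s\ge4$ would force the collection $A^{(4)}_{12}+A^{(2)}_4$, whose rank is too small. Thus $s+w\le3$ and $T\ge15$. If $T\ge16$ we get at least $24-2$.

If $T=15$ then $F(4,15)=21$, and this value is attained only by the partition $(4,4,4,3)$. A loss can come only from a piece with $j=3$ and $e\equiv1\bmod3$, and it equals $1$. In that case $e\ne11,12$, so $F(3,e)+\binom{15-e}2\ge22$. The total is again at least $21$.

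\smallskip
3. Let $J=3$. Then $\sigma<2$, so $s\le7$. Suppose first that $A^{(2)}_6$ occurs. The other long piece contributes at least $\binom72=21$, unless it is $D_{10}$ with the cluster $A_3$ and the short part is $E_7$. Then it contributes $15$. The pieces $A^{(2)}_6$ and $E_7$ contribute at least $6$, $4+2$ or $\frac{31}6$, according as $A^{(2)}_6$ contains $0$, $1$ or $2$ clusters.

If $A^{(2)}_6$ does not occur then $\sigma<(7-w)/4$. (A long piece with $j=3$ has $N=24-s\ge17$.) If $T\ge13$ we get at least $22-1$. If $T\le12$, then \eqref{shortlist} leaves the following possibilities, none of which has a loss.
\begin{itemize}
\item $w=2$, $r=5$, $T=12$, and the short part is $A^{(2)}_4$. The third long piece has $\nu<\frac45$ and contains a cluster, so it has $e\le2$. The long pieces give at least $1+10+10$.
\item $r=5$, $T=12$, and the short part is $D^s_5$ or $A^{(2)}_5$ with $w=1$, or $E_6$, $D^s_6$ or $A^{(3)}_6$ with $w=0$. By Lemma~\ref{small} the total exceeds $18+2$.
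\item The short part is $E_6$ with $w=1$, or $E_7$ with $w=0$. If $r=4$ then $T=12$ and the total exceeds $18+2$. If $r=5$ then $T=11$ and it exceeds $15+5$.
\end{itemize}

4. Let $J=2$. The piece $A^{(2)}_6$ cannot occur, as it would give $s=17>14\sigma/3$. So $\sigma<(10-w)/4$. If neither $E_6$ nor $E_7$ occurs then $s\le4\sigma$, so $s+w\le9$. If one of them occurs, \eqref{shortlist} gives the same bound, except when $w=1$ and the short part is $E_7+A_2$.

In that case the long piece of type $A$ has $\nu<\frac56$, so its rank is at most~$4$. For $r\le3$ the long pieces give at least $\binom42+\binom62=21$. For $r=4$ they give at least $\binom32+\binom62=18$, and $E_7$ adds more than $2$.

If $s+w\le9$ then $T\ge10$. We have $F(2,11)=25$ and $F(2,10)=20$. When $T=10$ we have $r=4$ and $s=9-w>3\sigma$, so some short piece has rank at least $4$. It contains at most one cluster $A_1$, so it has a mirror and adds a positive amount.

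\smallskip
5. Let $J=1$. The long piece gives $\binom T2\ge21$ unless $s+w\ge14$. In that case the short pieces have total excess greater than $1$, since $\sigma<3$ if $w=1$ and $\sigma<\frac{13}4$ if $w=0$. So two of them are exceptional, and the collection is $D_{10}+E_6+E_7$ or $A^{(1)}_9+2E_7$.

We still have $T\ge7$ unless the long piece contains the cluster $A_3$, and then it gives $15$. If one exceptional piece has no cluster it adds at least $\frac{31}6$. Otherwise each has one cluster $A_1$, and together they add at least $\frac{220}{83}+\frac{65}{27}>5$.
\end{proof}

With Lemma~\ref{formal}(ii) this proves Theorem~\ref{local} when $R$ has rank $23$. It remains to treat rank~$24$.

\begin{proposition}\label{rank24}
Suppose that a collection of pieces contains all three clusters and has total rank $24$ and total norm $4$. Then the hyperplane $\sum y_i=0$ in $\prod V_i$ has index greater than $20$.
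\end{proposition}

\begin{proof}
We have $\sum e_i=19$. In an inactive piece $\omega$ lies in the span of the clusters, so $\nu$ is a sum of some of the numbers $\frac12,\frac12,\frac34$. This excludes $E_6$ and $E_7$, and shows that the total norm $\nu_0$ of the inactive pieces is one of $0,\frac12,\frac34,1,\frac54,\frac74$.

An inactive piece of type $D$ contains both clusters $A_1$ and has $k=e$. In any other inactive piece the clusters involve every coordinate, so $e$ is at most the number of clusters, and $e\le2\nu$. In both cases
\begin{equation}\label{inactive}
\iota(V)\ge3e-6\nu .
\end{equation}

1. Suppose that only one piece is active, and let $\nu_1=4-\nu_0$ be its norm. If there is an inactive piece of type $D$, then either $\nu_1=3$, or $\nu_1=\frac94$ and there is also a piece $A_3$. The pieces of norm $3$ are $A^{(4)}_{15}$, $A^{(6)}_{11}$ and $D^s_{12}$, and those of norm $\frac94$ are $A^{(3)}_{11}$ and $D^s_9$. So the piece of type $D$ has rank at least $9$, and gives at least $\binom72=21$.

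If there is no such piece, the active one has rank at least $19-2\nu_0>14\nu_1/3$. It is therefore long of type $A$, with $17\le N\le25$. The only solution of $j(N-j)/N=4-\nu_0$ is then $j=5$, $N=25$. Lemma~\ref{pencil}(ii) with $k=15$ and $c=2$ gives~$22$.

\smallskip
2. Suppose that at least two pieces are active and that one of them, say the first, is short or of type $D$. The general fibre of $y_1$ is isomorphic to the product of $V_1^*$ with the slice of $\prod_{i>1}V_i$. We apply Lemmas~\ref{formal} and~\ref{cut}, and conclude by Proposition~\ref{rank23}.

\smallskip
3. Suppose that at least two pieces are active and that all active pieces are long of type $A$. Fixing general values of the $y_i$ with sum zero, we get the product of the slices of the active pieces and the systems of the inactive ones. By~\eqref{Aslice} an active piece has
\[
\iota(V^*)\ge3e-7j,
\]
except that we must subtract $\frac12$ when $(j,e)=(1,4)$. Indeed this is trivial for $e<2j$. Otherwise take $c=\min(3,\lfloor e/j\rfloor-1)$, or $c=4$ if $j=1$ and $e\ge5$.

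Let $J\le5$ be the sum of the $j$ over the active pieces, and $q\le J$ the number of them with $(j,e)=(1,4)$. By~\eqref{inactive} the index is at least
\[
57-7J-\tfrac12q-6\nu_0 .
\]
This is at least $24$ if $J\le3$. If $J=4$ then $\nu_0\le1$ by~\eqref{longnorm}, and it is at least $21$. If $J=5$ the active pieces have norm $\frac{55}{16}$ or more than $\frac72$, so $\nu_0=0$ and the bound is $22-q/2$.

Finally, $q\ge4$ would mean five pieces with $j=1$ and $e=4,4,4,4,3$. One of them contains the cluster $A_3$, so $\sum1/N_i\le\frac35+\frac14+\frac18<1$. This contradicts $\sum(1-1/N_i)=4$.
\end{proof}

This completes the proof of Theorem~\ref{local}, and hence of Theorems~\ref{koecher} and~\ref{main}.

\begin{remark}\label{eleven}
For $d=11$ one can take $l=\varpi_1+\varpi_4$. The lattice $K$ is again spanned by $A_3+2A_1$ and a vector $v$ of norm $4$, but now one $A_1$ is orthogonal to $v$. The component of $R$ containing it may contribute nothing to the norm of $v$. The numerical conditions then allow a product of six systems as in Lemma~\ref{pencil}(i) with $j=1$ and $k=3$. Taking $b_1=0$ and the function $\prod_{a<b}(z_a^{-1}-z_b^{-1})$ on each factor, we see that this product has index only $18$. So the argument above does not determine the Kodaira dimension of $\Msp{22}$.
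\end{remark}

\end{document}
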